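\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\gamma}
\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\avg}{\frac1{|S|}\sum_{x\in S}}

\title{Periodic graphs and manifolds with a hyperbolic symmetry group:\\
absolutely continuous spectrum under weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral gaps of a periodic operator survive every small perturbation. Whether its bands keep absolutely continuous spectrum under a small random perturbation is the problem of extended states. We treat this problem for an arbitrary non-elementary Gromov hyperbolic symmetry group. On every graph that is periodic with respect to such a group, the Anderson model at weak disorder almost surely has absolutely continuous spectrum. Moreover, on compact subsets of an energy interval next to the bottom of the spectrum, the weight of the singular spectrum tends to zero with the disorder. The same holds on periodic Riemannian manifolds with random rank-one impurities, and on the hyperbolic space it holds throughout the interior of the spectrum. The single-site law is any centred law with a bounded, compactly supported density.
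\end{abstract}

\section*{Introduction}

Let $M$ be a connected Riemannian manifold or a connected locally finite graph. We call $M$ \textit{$\Gamma$-periodic} if a discrete group $\Gamma$, not necessarily abelian, acts on it by isometries, freely, properly discontinuously and with compact quotient. In $L_2(M)$ we consider
\[
H^0=-\Delta_M+V,
\]
where $\Delta_M$ is the Laplace--Beltrami operator or the graph Laplacian, and $V$ is a bounded real $\Gamma$-invariant function.

Much is known about the gaps in $\sigma(H^0)$. O.~Post \cite{Post} constructed periodic manifolds with any finite number of gaps, and A.~Khrabustovskyi \cite{Khr} placed the gaps arbitrarily close to preassigned intervals. Gaps for non-abelian groups were obtained by F.~Lled\'o and O.~Post \cite{LP} and by R.~Schoen and H.~Tran \cite{ST}.

The purpose of such constructions is a medium that insulates in the gaps and conducts in the bands. The first property is stable under small imperfections. The second need not be: on the line, arbitrarily weak disorder destroys the absolutely continuous spectrum. Thus the control of gaps leaves open the question of the nature and stability of the spectrum of a covering, which goes back to S.-T.~Yau (see \cite{LP}).

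Absolutely continuous spectrum at weak disorder was proved for regular trees by A.~Klein \cite{Klein}. Other proofs were given in \cite{ASW,FHS}, and trees of finite cone type were treated in \cite{KLW}. M.~Aizenman and S.~Warzel \cite{AW1} discovered that on trees it can be produced by rare resonances. Their criterion for general graphs \cite{AW2} concerns continuous spectrum, which may be singular. Recently S.~Becker and I.~Oltman \cite{BO} obtained absolutely continuous spectrum on the hyperbolic square lattice; this is the work closest to ours. The lattice $\mathbb Z^d$, $d\ge3$, is the subject of the preprint \cite{OAI}. For results without disorder see \cite{Bor,Nach}.

Our goal is to prove the existence of extended states for \textit{all} non-elementary hyperbolic groups, with no assumption of planarity, on the dimension, or on the presentation of the group.

Let $X$ be a set on which $\Gamma$ acts freely with finitely many orbits. Let $\{\phi_x\}_{x\in X}$ be an orthonormal family of non-negative compactly supported functions on $M$ with $\phi_{\g x}=\phi_x\circ\g^{-1}$. Let $\omega_x$, $x\in X$, be independent identically distributed random variables with mean zero and a bounded, compactly supported density $\varrho$. We set
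\begin{equation}\label{model}
H^\eps=H^0+\eps\sum_{x\in X}\omega_x(\cdot,\phi_x)\phi_x .
\end{equation}
If $M$ is a graph, $X$ is its vertex set and $\phi_x=\delta_x$, this is the usual Anderson model. On a manifold it is an Anderson type Hamiltonian in the sense of \cite{JL}. By $\mu_x^\eps=\mu_x^{\eps,ac}+\mu_x^{\eps,s}$ we denote the spectral measure of $H^\eps$ at $\phi_x$, split into its absolutely continuous and singular parts.

\begin{theorem}[Main Theorem]\label{main}
Let $\Gamma$ be a non-elementary Gromov hyperbolic group and let $\lambda_0=\inf\sigma(H^0)$. There is $\delta>0$, depending only on $H^0$, such that for every non-degenerate compact interval $I\subset J=(\lambda_0,\lambda_0+\delta)$ and every $x\in X$
\begin{equation}\label{mainlim}
\lim_{\eps\to0}\E\,\mu_x^{\eps,s}(I)=0,\qquad
\lim_{\eps\to0}\E\,\mu_x^{\eps,ac}(I)=\mu_x^0(I)>0 .
\end{equation}
In particular, for every sufficiently small $\eps>0$, the operator $H^\eps$ almost surely has absolutely continuous spectrum in $I$.

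If $M$ is the hyperbolic space $\mathbb H^n$, $n\geq 2$, and $V=0$, one can take $J=((n-1)^2/4,\infty)$.
\end{theorem}

\begin{remark}
The theorem covers every Cayley graph of a non-elementary hyperbolic group, every regular tiling of the hyperbolic plane by compact polygons, and the universal covering of every closed negatively curved manifold. On a graph the Anderson model has pure point spectrum for large $\eps$ \cite{AM}, so both spectral regimes occur on all these graphs.
\end{remark}

The idea of the proof comes from \cite{AW1}. Suppose that the spectrum is singular. Then a suitable value of a single $\omega_x$ makes the Green function at $x$ enormous. A wave emitted at a point $o$ reaches exponentially many sites $x$, so with appreciable probability one of them is resonant. This multiplies $\|(H^\eps-z)^{-1}\phi_o\|$ by an exponentially large factor. On the other hand, non-amenability of $\Gamma$ forces the logarithm of this norm to stay near its median.

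On trees such arguments rest on a product formula for the Green function, which is not available here. We replace it by the rapid decay property of $\Gamma$, which bounds correlations between resonances, and by the spectral gap of the Bernoulli shift. Lower bounds are carried from complex energies to the real axis by subharmonicity, in the spirit of \cite{ASW}.

Section \ref{sec1} collects known facts. In Section \ref{sec2} we define regular intervals of $H^0$ and state Theorem \ref{th2}, by which the singular spectrum has small weight on them. It is proved in Section \ref{sec3}. In Section \ref{sec4} we find a regular interval and finish the proof of the Main Theorem.

\section{Theoretical background}\label{sec1}

Fix a finite symmetric generating set $\Sigma\not\ni e$ of $\Gamma$, with word length $|\g|$ and distance $d(u,v)=|u^{-1}v|$. Fix also a relatively compact fundamental domain $D\subset M$.

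\textit{Rapid decay.} The group has this property if there are $C,\sigma$ such that
\begin{equation}\label{RD}
\|u*v\|_{\ell_2}\le C(1+r)^\sigma\|u\|_{\ell_2}\|v\|_{\ell_2}
\quad\text{whenever }\operatorname{supp}u\subset\{|\g|\le r\}.
\end{equation}
Hyperbolic groups have it \cite{Jol,Har}. The non-elementary ones are non-amenable and grow exponentially.

\textit{The Bernoulli shift.} The representation of $\Gamma$ on mean-zero square integrable functions of $\omega$ is a sum of representations $\ell_2(\Gamma/\Lambda)$ with $\Lambda$ finite. If $\Gamma$ is non-amenable, it therefore has a spectral gap, so $\PP(A)\PP(A^c)\le C\sum_{\g\in\Sigma}\PP(A\triangle\g A)$ for every event $A$. Integration over the level sets of a real random variable $F$ gives
\begin{equation}\label{poinc}
\E|F-\operatorname{med}F|\le C\sum_{\g\in\Sigma}\E|F-F\circ\g| ,
\end{equation}
where $\operatorname{med}F$ is the smallest median.

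\textit{The trace.} The formula $\tau(A)=\operatorname{Tr}(1_DA1_D)$ defines a normal semifinite trace on the bounded $\Gamma$-invariant operators in $L_2(M)$ \cite{At}. The measure $B\mapsto\tau(1_B(H^0))$ is locally finite.

\textit{Boundary values} (see \cite{Gar}). For $z\in\C_+$ let $p_z(\lambda)=\pi^{-1}\Im(\lambda-z)^{-1}$. Let $\nu$ be a finite complex measure and $F$ a Herglotz function, that is, a holomorphic map of $\C_+$ into itself. For $\eta\ge0$ and $u>0$, Kolmogorov's inequalities read
\begin{equation}\label{weak}
\Big|\Big\{\lambda:\Big|\int\frac{d\nu(y)}{y-\lambda-i\eta}\Big|\ge u\Big\}\Big|\le\frac{C|\nu|(\R)}u,
\qquad
\int_{|F(\lambda+i0)|\ge u}p_z\,d\lambda\le\frac{C|F(z)|}u .
\end{equation}
If $F$ is a finite product of linear combinations of Herglotz functions, it lies in the Smirnov class, and
\begin{equation}\label{jensen}
\log|F(z)|\le\int\log|F(\lambda+i0)|\,p_z(\lambda)\,d\lambda .
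\end{equation}

\textit{Finite-rank formulae} (see \cite{AWb}). For $z\in\C_+$ put
\begin{gather*}
v_x=\eps\omega_x,\qquad g_x=(H^\eps-z)^{-1}\phi_x,\qquad G(x,y)=(g_x,\phi_y)=G(y,x),\\
f_x=g_x/G(x,x),\qquad \psi_x(y)=G(x,y)/G(x,x).
\end{gather*}
We display $z$ when necessary, and a superscript $0$ refers to $\eps=0$. We have $\Im G(x,x)=\Im z\,\|g_x\|^2$. By the resolvent identity,
\begin{equation}\label{rank1}
G(x,x)=\frac1{v_x-s_x},\qquad g_y=g_y^{(x)}+\frac{\psi_x(y)f_x}{v_x-s_x},
\end{equation}
where $s_x$, $f_x$, $\psi_x(y)$ and $g_y^{(x)}$ do not depend on $v_x$. The measure $\mu^{\eps,s}_x$ is carried by $\{\lambda:s_x(\lambda+i0)=v_x\}$. The integral of $\mu_x^\eps$ over $v_x\in\R$ is the Lebesgue measure (spectral averaging). Finally, for $x\ne y$ the inverse of the $2\times2$ matrix $G|_{\{x,y\}}$ equals $\operatorname{diag}(v_x,v_y)$ plus a matrix independent of $v_x,v_y$.

\section{Regular intervals}\label{sec2}

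\begin{definition}
An open interval $J$ is \textit{regular} if for every $o\in X$ and every $E\in J$ there are a disc $\mathcal U$ centred at $E$ and constants $c,C>0$ such that for all $\g\in\Gamma$:
\begin{itemize}
\item[(R1)] $G^0(o,\g o;z)$ extends holomorphically from $\mathcal U\cap\C_+$ to $\mathcal U$, and the extension is bounded by $Ce^{C|\g|}$;
\item[(R2)] $|G^0(o,\g o;z)|\le Ce^{-c|\g|}$ for $z\in\mathcal U\cap\C_+$.
\end{itemize}
\end{definition}

On a group of exponential growth, (R2) does not force $J$ to lie in a gap. It expresses the attenuation of a wave that spreads over exponentially large spheres.

\begin{theorem}\label{th2}
Let $\Gamma$ be a non-amenable group with the rapid decay property, and let $I$ be a non-degenerate compact subinterval of a regular interval. Then $\E\,\mu_o^{\eps,s}(I)\to0$ as $\eps\to0$, for every $o\in X$.
\end{theorem}

\section{Proof of Theorem \ref{th2}}\label{sec3}

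We fix $o$ and identify its orbit with $\Gamma$, writing $|x|=|\g|$ for $x=\g o$. For $E\in I$ we put
\[
\eta_0=\eps^{5/4},\qquad z_0=E+i\eta_0,\qquad Z_x(E)=\int p_{z_0}\,d\mu_x^{\eps,s}.
\]
For small $\eps$ and $\lambda\in I$ we have $\int_Ip_{z_0}(\lambda)\,dE\ge1/4$. Hence
\begin{equation}\label{goal}
\E\,\mu_o^{\eps,s}(I)\le4\int_I\E Z_o(E)\,dE .
\end{equation}
The height $\eta_0$ is large enough for perturbation theory to apply at $z_0$. It is also small enough for the wave to travel a distance $1/\eta_0\gg1/\eps$, which will compensate for the size $1/\eps$ of the density of $v_x$.

Subsection \ref{ss1} contains general estimates. In Subsection \ref{ss2} we find an exponentially large set of sites reached by the wave. In Subsection \ref{ss3} we count the resonant sites in this set, and in Subsection \ref{ss4} we estimate the right-hand side of \eqref{goal}.

By $\PP_z$ and $\E_z$ we denote probability and expectation on the pairs $(\omega,\lambda)$ with respect to $\PP\otimes p_z(\lambda)d\lambda$. Throughout, $\eps$ is small and the constants $c,C>0$ do not depend on it.

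\subsection{A priori estimates}\label{ss1}

Let $\mu_{xy}(B)=(1_B(H^\eps)\phi_x,\phi_y)$ and $Q(x,y)=\E\,|\mu_{xy}|(\R)$.

\begin{lemma}\label{lmQ}
If $S,S'\subset\{x\in\Gamma o:|x|\le r\}$, then
\[
\sum_{x\in S}\sum_{y\in S'}Q(x,y)\le C(1+r)^{2\sigma}|S|^{1/2}|S'|^{1/2}.
\]
\end{lemma}

\begin{proof}
For an interval $B$ put $q_B(\g)=(\E\|1_{\g D}1_B(H^\eps)\phi_o\|^2)^{1/2}$. Then $\|q_B\|_{\ell_2}^2=\E\mu_o^\eps(B)$. Since $1_B(H^\eps)$ is a projection, stationarity and the Cauchy inequality give
\[
\E|\mu_{xy}(B)|\le\sum_\g q_B(x^{-1}\g)\,q_B(y^{-1}\g).
\]
The sum of the right-hand side over $S\times S'$ equals $(1_S*q_B,1_{S'}*q_B)$. By \eqref{RD} it is at most $C(1+r)^{2\sigma}|S|^{1/2}|S'|^{1/2}\,\E\mu_o^\eps(B)$. Sum over the dyadic intervals $B$ of length $2^{-k}$, let $k\to\infty$, and use monotone convergence.
\end{proof}

\begin{lemma}\label{lmA}
Let $p$ and $q\ne0$ be vectors in a Hilbert space, $s\in\C$, $r>0$ and $0<\theta\le1/2$. The set of real $v$ with
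\[
0<|v-s|\le r,\qquad\Big\|p+\frac q{v-s}\Big\|\le\frac{\theta\|q\|}{|v-s|}
\]
has Lebesgue measure at most $4\theta r$.
\end{lemma}

\begin{proof}
Let $b=(p,q)/\|q\|^2$. Every such $v$ satisfies $|b(v-s)+1|\le\theta$. If the set is non-empty, then $|b|\ge1/(2r)$, and the set lies in an interval of length $2\theta/|b|$.
\end{proof}

For $\eta>0$ let $m_\eta(\lambda)=\operatorname{med}\|g_o(\lambda+i\eta)\|$ and
\[
\mathcal D_\eta(\lambda)=\E\big|\log\|g_o(\lambda+i\eta)\|-\log m_\eta(\lambda)\big| .
\]

\begin{lemma}\label{lmD}
Uniformly for small $\eta>0$,
\[
\int_\R\frac{\mathcal D_\eta(\lambda)}{1+\lambda^2}\,d\lambda\le C\log(1/\eps).
\]
\end{lemma}

\begin{proof}
The functions $G^0(o,\g o;z)$ are positive for real $z<\lambda_0$. Hence there is $z_1\in\C_+$ at which they are non-zero for all $\g\in\Sigma\cup\{e\}$. For small $\eps,\eta$ and all $\omega$ we then have $|G(o,\g o;z_1+i\eta)|\ge c$.

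From now on all quantities are taken at $\lambda+i\eta$. By \eqref{weak} and \eqref{jensen}, $\E_{z_1}\big|\log|G(o,\g o)|\big|\le C$. Let $\{x,y\}=\{o,\g o\}$ with $\g\in\Sigma$. It follows that $\E_{z_1}\big|\log|\psi_x(y)|\big|\le C$. Put
\[
\Theta=\frac{\|g_y\|}{|\psi_x(y)|\,\|g_x\|}.
\]
Apply Lemma \ref{lmA} to \eqref{rank1} with $r=\theta^{-1/2}$, and apply \eqref{weak} to $-1/G(x,x)=s_x-v_x$. For $\theta\le1/2$ this gives
\[
\PP_{z_1}(\Theta\le\theta)\le C\eps^{-1}\theta^{1/2}+\PP_{z_1}\big(|v_x-s_x|>\theta^{-1/2}\big)\le C\eps^{-1}\theta^{1/2}.
\]
Thus $\E_{z_1}\log^+(\|g_x\|/\|g_y\|)\le C\log(1/\eps)$. The same holds with $x$ and $y$ interchanged. It remains to use \eqref{poinc} for each $\lambda$.
\end{proof}

Define
\[
I_\eps=\Big\{E\in I:\ \liminf_{k\to\infty}\int\mathcal D_{1/k}\,p_{z_0}\,d\lambda<L\Big\},\qquad L=\log^2(1/\eps).
\]
Since $\int_Ip_{z_0}(\lambda)\,dE\le C(1+\lambda^2)^{-1}$, Lemma \ref{lmD} and Fatou's lemma show that
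\begin{equation}\label{Ieps}
|I\setminus I_\eps|\to0\quad\text{as }\eps\to0 .
\end{equation}
For $E\in I_\eps$ there are arbitrarily small $\eta>0$ with
\begin{equation}\label{conc}
\E_{z_0}\big|\log\|g_x(\lambda+i\eta)\|-\log m_\eta(\lambda)\big|\le L\quad\text{for all }x\in\Gamma o .
\end{equation}

\subsection{The sites reached by the wave}\label{ss2}

By (R2) with $\g=e$, we have $\|g_x^0(z)\|^2\le C/\Im z$ for all $x\in X$ and all $z\in\C_+$ near $I$.

\begin{lemma}\label{lmP}
Uniformly in $E\in I$, we have $\E\|g_o(z_0)-g_o^0(z_0)\|^2\le C\eps^{1/4}/\eta_0$. Consequently, for every event $A$ and every $x\in\Gamma o$,
\begin{equation}\label{UI}
\pi\,\E(1_AZ_x)\le\E\big(1_A\Im G(x,x;z_0)\big)\le2\,\PP(A)\Im G^0(o,o;z_0)+C\eps^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
With $W=H^\eps-H^0$ we have
\[
g_o-g_o^0=-\big(1-(H^\eps-z_0)^{-1}W\big)\sum_{x\in X}v_x\,G^0(o,x)\,g_x^0 .
\]
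The operator in front has norm at most $C\eps/\eta_0$. Since the $v_x$ are centred and independent, the expected squared norm of the sum is at most $C\eps^2\eta_0^{-2}$. The resulting bound is $C\eps^4\eta_0^{-4}=C\eps^{1/4}/\eta_0$. Now \eqref{UI} follows from $\Im G(x,x;z_0)=\eta_0\|g_x\|^2$.
\end{proof}

\begin{lemma}\label{lmB}
For almost every $E\in I$ with $\Im G^0(o,o;E+i0)>0$ there is $c_0>0$ such that for small $\eta_0$
\[
\sum_{x\in\Gamma o,\ |x|>c_0/\eta_0}|G^0(o,x;z_0)|^2\ge c_0/\eta_0 .
\]
\end{lemma}

\begin{proof}
Let $B=[E-\eta_0,E+\eta_0]$ and $P=1_B(H^0)$. By (R1), the measure $\mu_o^0$ has a continuous density near $E$, so $\mu_o^0(B)\ge c\eta_0$. By Lebesgue's differentiation theorem, $\tau(P)\le C\eta_0$ for almost every $E$.

Let $\Pi$ be the projection onto the closed span of $\{\phi_x\}_{x\in\Gamma o}$. Then $\tau(\Pi A\Pi)=(A\phi_o,\phi_o)$ for invariant $A$. The Cauchy inequality gives
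\[
\mu_o^0(B)^2=\tau(P\cdot P\Pi P)^2\le\tau(P)\,\tau\big((\Pi P\Pi)^2\big).
\]
Moreover $P\le2\eta_0F$, where $F=\Im(H^0-z_0)^{-1}$. Therefore
\begin{equation}\label{total}
\sum_{x\in\Gamma o}|G^0(o,x;z_0)|^2\ge\tau\big((\Pi F\Pi)^2\big)\ge\frac{\mu_o^0(B)^2}{4\eta_0^2\,\tau(P)}\ge\frac c{\eta_0}.
\end{equation}

Now let $r\le1/\eta_0$ be large. By (R1), the function $u(z)=\log\sum_{|x|\le r}|G^0(o,x;z)|^2$ is subharmonic on a lower half-disc of fixed radius centred at $E+i/r$. On its diameter $u\le\log\|g_o^0\|^2\le\log(Cr)$, and on its arc $u\le Cr$. The harmonic measure of the arc seen from $z_0$ is at most $C/r$. Hence
\[
\sum_{|x|\le r}|G^0(o,x;z_0)|^2\le Cr .
\]
Take $r=c_0/\eta_0$ with $c_0$ small, and subtract this from \eqref{total}.
\end{proof}

Fix $E$ as in Lemma \ref{lmB}. The constants may now depend on $E$. Consider the sets
\[
S_j=\{x\in\Gamma o:\ |x|>c_0/\eta_0,\ \ 2^{-j-1}<|G^0(o,x;z_0)|\le2^{-j}\}.
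\]
By (R2), a non-empty $S_j$ has $j\ge c/\eta_0$ and lies in $\{|x|\le Cj\}$. Put
\[
n_j=\sum_{x\in S_j}|G^0(o,x;z_0)|^2,\qquad e_j=\sum_{x\in S_j}\E|G(o,x;z_0)-G^0(o,x;z_0)|^2 .
\]
Then $\sum n_j\ge c_0/\eta_0$ by Lemma \ref{lmB}, and $\sum e_j\le C\eps^{1/4}/\eta_0$ by Lemma \ref{lmP}. The indices with $n_j<j^{-2}$ or $e_j>\eps^{1/8}n_j$ contribute at most $2+C\eps^{1/8}/\eta_0$ to $\sum n_j$. So some index $j$ satisfies neither inequality. We fix it and write $S=S_j$ and $t=2^{-j}$. Then
\begin{equation}\label{S}
j\ge c\,\eps^{-5/4}=c/\eta_0,\qquad |S|\ge j^{-2}t^{-2},
\end{equation}
and Lemma \ref{lmQ} gives
\begin{equation}\label{QS}
\avg Q(o,x)\le j^Ct,\qquad\sum_{x,y\in S}Q(x,y)\le j^C|S| .
\end{equation}

The event $\Omega_x=\{|\psi_x(o;z_0)|\ge\eta_0t/4\}$ does not depend on $v_x$. Since $|G(x,x;z_0)|\le1/\eta_0$, it occurs whenever $|G(o,x;z_0)-G^0(o,x;z_0)|\le t/4$. By Chebyshev's inequality,
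\begin{equation}\label{Om}
\avg\PP(\Omega_x^c)\le16\,\eps^{1/8}.
\end{equation}

We now carry this lower bound to the real axis. Put $K=\exp(j^{9/10})$.

\begin{lemma}\label{lmT}
We have
\[
\avg\PP_{z_0}\big(\Omega_x\cap\{|\psi_x(o;\lambda+i0)|<2t/K\}\big)\le Cj^{-9/10}\log j .
\]
\end{lemma}

\begin{proof}
Choose $h\in\operatorname{dom}H^0$ with $(\phi_o,h)\ne0$. The identity $(\phi_o,h)=(g_o,(H^\eps-\bar z_0)h)$ shows that $\|g_o(z_0)\|\ge c$ for all $\omega$. Hence
\begin{equation}\label{low}
|G(x,x;z_0)|\ge c\eta_0,\qquad x\in\Gamma o .
\end{equation}
By \eqref{weak}, the boundary values satisfy
\[
\E_{z_0}\log^+\frac1{|G(x,x)|}\le C\log j,\qquad
\E_{z_0}\log^+\frac{|G(o,x)|}t\le1+\log\Big(1+\frac{CQ(o,x)}{\eta_0t}\Big).
\]
By \eqref{QS} and concavity of the logarithm, the average over $S$ of $\E_{z_0}\log^+|\psi_x(o)/t|$ is at most $C\log j$. On $\Omega_x$, inequality \eqref{jensen} gives
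\[
\int\log^+|t/\psi_x(o)|\,p_{z_0}\,d\lambda\le\int\log^+|\psi_x(o)/t|\,p_{z_0}\,d\lambda+\log(4/\eta_0).
\]
The lemma follows from Markov's inequality.
\end{proof}

\subsection{Counting the resonances}\label{ss3}

Put
\[
\ell=t^{3/2},\qquad\kappa=\eps^{1/16},\qquad
\W=\{s\in\R:\ \PP(|v_x-s|\le\ell)\ge\kappa\ell/\eps\}.
\]
The range of $v_x$ is covered by $C\eps/\ell$ intervals of length $\ell$. Each of them that is not contained in $\W$ has probability less than $\kappa\ell/\eps$. Thus
\begin{equation}\label{Wc}
\PP(v_x\notin\W)\le C\kappa .
\end{equation}

The next lemma is the main step. Note that the condition $s_x\in\W$ requires $s_x$ to be real.

\begin{lemma}\label{lmR}
As $\eps\to0$ through values with $E\in I_\eps$,
\[
\avg\PP_{z_0}\big(\Omega_x\cap\{s_x(\lambda+i0)\in\W\}\big)=o(\eps).
\]
\end{lemma}

\begin{proof}
Take $\eta>0$ satisfying \eqref{conc}. Let $A_x$ be the part of the event in the statement on which
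\[
|s_x(\lambda+i\eta)-s_x(\lambda+i0)|\le\ell,\qquad
|\psi_x(o;\lambda+i\eta)|\ge\frac tK,\qquad
\|f_x(\lambda+i\eta)\|\ge\frac{m_\eta(\lambda)}K .
\]
This event does not depend on $v_x$.

Since $\|f_x\|=\|g_x\|/|G(x,x)|$, the third condition can fail only if $\|g_x\|<m_\eta K^{-1/2}$ or $|G(x,x)|>K^{1/2}$. By \eqref{conc} and \eqref{weak}, this has probability at most $2Lj^{-9/10}+C\eta_0^{-1}K^{-1/2}$. For the first two conditions we use Lemma \ref{lmT} and the almost sure convergence to boundary values, taking $\eta$ small enough for the given $\eps$. By \eqref{S}, $j^{9/10}\ge c\eps^{-9/8}$, so all these losses are $o(\eps)$ on average over $S$. It therefore suffices to prove that
\[
\bar p:=\avg\PP_{z_0}(A_x)=o(\eps).
\]

Let $\theta=\kappa/(16\|\varrho\|_\infty)$. We call $x$ \textit{resonant} if $A_x$ occurs, $|v_x-s_x(\lambda+i0)|\le\ell$, and at the point $\lambda+i\eta$
\[
\|g_o\|>\theta\,\frac{|\psi_x(o)|\,\|f_x\|}{|v_x-s_x|}.
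\]
Let $N$ be the number of resonant sites in $S$. If $N>0$, then
\[
\|g_o(\lambda+i\eta)\|\ge\frac{\theta\, t\,m_\eta(\lambda)}{2\ell K^2}\ge t^{-1/4}m_\eta(\lambda).
\]
Hence \eqref{conc} yields
\begin{equation}\label{N0}
\PP_{z_0}(N>0)\le CL/j .
\end{equation}

\textit{The first moment.} Fix $\lambda$ and all variables except $v_x$, in such a way that $A_x$ occurs. By the definition of $\W$ and Lemma \ref{lmA} with $r=2\ell$, the conditional probability that $x$ is resonant is at least
\[
\kappa\ell/\eps-8\theta\ell\|\varrho\|_\infty/\eps=\kappa\ell/(2\eps).
\]
Thus
\begin{equation}\label{N1}
\E_{z_0}N\ge\frac{\kappa\ell|S|}{2\eps}\,\bar p .
\end{equation}

\textit{The second moment.} We use a two-site argument of Minami's type \cite{Min}, at the point $\lambda+i0$. If $x$ and $y$ are resonant, then $|G(x,x)|\ge1/\ell$ and $|G(y,y)|\ge1/\ell$. There are two cases.

In the first case $|G(x,y)|\ge1/(2\ell)$; this includes $x=y$. By \eqref{weak}, its probability is at most $C\ell\eta_0^{-1}Q(x,y)$.

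In the second case $|G(x,y)|<1/(2\ell)$. Then the matrix $(G|_{\{x,y\}})^{-1}$ has norm at most $2\ell$, so both of its diagonal entries are at most $2\ell$ in modulus. For the $yy$-entry this has probability at most $C\ell/\eps$, conditionally on everything except $v_y$. The $xx$-entry does not depend on $v_y$ and equals $1/F$, where
\[
F=G(x,x)-G(x,y)^2/G(y,y)
\]
is a Herglotz function. We have $|G(x,y;z_0)|\le|\mu_{xy}|(\R)/\eta_0$ and $|\mu_{xy}|(\R)\le1$. Together with \eqref{low} and \eqref{UI} this gives
\[
|F(z_0)|\le C\eta_0^{-3}\le\frac1{4\ell},\qquad \E\Im F(z_0)\le C+C\eta_0^{-3}Q(x,y).
\]
Applying \eqref{weak} to $F-\operatorname{Re}F(z_0)$, we get
\[
\PP_{z_0}\big(|F|\ge1/(2\ell)\big)\le C\ell\big(1+\eta_0^{-3}Q(x,y)\big).
\]

We now sum over $x,y\in S$. By \eqref{S}, both $\ell|S|\ge j^{-2}2^{j/2}$ and $|S|$ exceed any fixed power of $j$, while $1/\eta_0\le Cj$. Hence \eqref{QS} gives
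\begin{equation}\label{N2}
\E_{z_0}N^2\le j^C\ell|S|+\frac{C\ell^2}\eps\big(|S|^2+j^C|S|\big)\le\frac{C\ell^2|S|^2}\eps .
\end{equation}

Finally, $(\E_{z_0}N)^2\le\PP_{z_0}(N>0)\,\E_{z_0}N^2$. By \eqref{N0}--\eqref{N2},
\[
\bar p\le C\kappa^{-1}(\eps L/j)^{1/2}\le C\eps^{17/16}\log(1/\eps)=o(\eps).\qedhere
\]
\end{proof}

\subsection{End of the proof}\label{ss4}

Recall that $\mu_x^{\eps,s}$ is carried by $\{s_x(\lambda+i0)=v_x\}$, and that $s_x$ and $\Omega_x$ do not depend on $v_x$. Spectral averaging gives
\[
\E\big(1_{\Omega_x}1_{\{v_x\in\W\}}Z_x\big)\le\frac{\|\varrho\|_\infty}\eps\,\PP_{z_0}\big(\Omega_x\cap\{s_x(\lambda+i0)\in\W\}\big).
\]
By Lemma \ref{lmR}, the average of the right-hand side over $S$ tends to zero. By \eqref{UI}, \eqref{Om} and \eqref{Wc}, so does the average contribution of $\Omega_x^c\cup\{v_x\notin\W\}$ to $\E Z_x$. Since $\E Z_x=\E Z_o$, we obtain
\[
1_{I_\eps}(E)\,\E Z_o(E)\to0
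\]
for almost every $E\in I$ with $\Im G^0(o,o;E+i0)>0$. If $\Im G^0(o,o;E+i0)=0$, this follows directly from \eqref{UI}.

By \eqref{UI}, the functions $\E Z_o$ are uniformly bounded on $I$. In view of \eqref{Ieps} and dominated convergence, the right-hand side of \eqref{goal} tends to zero. Theorem \ref{th2} is proved.\qed

\section{End of the proof of Theorem \ref{main}: choice of the interval and concluding remarks}\label{sec4}

\begin{theorem}\label{th3}
Let $\Gamma$ be a non-elementary hyperbolic group. Then $J=(\lambda_0,\lambda_0+\delta)$ is regular for some $\delta>0$ depending only on $H^0$. Moreover $\mu_o^0(I)>0$ for every $o\in X$ and every non-degenerate interval $I\subset J$.
\end{theorem}

For real $z\le\lambda_0$, the Green function was studied in \cite{GL,Gou} for random walks and in \cite{LL} for negatively curved manifolds. We need it at complex points as well. We shall show that it solves a quadratic equation with a Fredholm linearization. The idea of reducing an infinite system for Green functions to finitely many equations was used by S.~Lalley \cite{Lal} for free products.

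\subsection{A quadratic identity}

Identify $L_2(M)$ with $\ell_2(\Gamma;L_2(D))$. An invariant operator $A$ has matrix entries $A_{uv}=A(u^{-1}v)$, which are operators in $L_2(D)$, and $(AB)(\g)=\sum_uA(u)B(u^{-1}\g)$. For $\alpha\ge0$ let $\B_\alpha$ be the Hilbert space of invariant kernels with
\[
\|A\|_\alpha^2=\sum_\g e^{-2\alpha|\g|}\|A(\g)\|_{HS}^2<\infty .
\]
We write $[A]_\alpha$ for the same expression with operator norms in place of Hilbert--Schmidt norms. Thus $[A]_\alpha\le\|A\|_\alpha$ and $[1]_\alpha=1$.

Let $T=e^{-H^0}$. Its integral kernel is symmetric and is bounded below by a positive constant on every compact set. For every $b>0$ and $0\le r\le1$,
\begin{equation}\label{heat}
\|T(\g)\|_{HS}+\|e^{-rH^0}(\g)\|\le C_be^{-b|\g|},\qquad\tau(T)<\infty .
\end{equation}
These facts follow from the Gaussian heat kernel bounds on manifolds \cite{Dav} and from the exponential series on graphs.

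Multiplication by $T$ on either side is bounded in each $\B_\alpha$. For $\alpha<\beta$ the map $A\mapsto TAT$ is compact from $\B_\alpha$ to $\B_\beta$. To see this, truncate $A$ to a large ball and approximate $T$ by finitely many blocks of finite rank.

Put $w_0=e^{\lambda_0}=1/\|T\|$. For $w\in\C\setminus[w_0,\infty)$ let
\[
U(w)=(1-wT)^{-1},\qquad R(w)=U(w)T .
\]
Then $R$ is holomorphic with values in $\B_0$, and
\begin{equation}\label{alg}
U=1+wR,\qquad R=T+wTR=T+wT^2+w^2TRT .
\end{equation}
For every bounded function $\chi$ on $\Gamma$ we have the commutator identity
\begin{equation}\label{comm}
[\chi,R]=U[\chi,T]U .
\end{equation}

Let $(u|v)_m=\frac12(d(m,u)+d(m,v)-d(u,v))$. Choose $\delta_0$ so that $(u|v)_m\ge\min\{(u|y)_m,(y|v)_m\}-\delta_0$ for all $u,v,y,m$. Fix $a>0$ with $e^{a\delta_0}\le2$. By Frink's lemma (see \cite{Sch}), for each $m\in\Gamma$ there is a metric $\rho_m$ on $\Gamma$ with
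\begin{equation}\label{frink}
\tfrac14e^{-a(u|v)_m}\le\rho_m(u,v)\le e^{-a(u|v)_m},\qquad u\ne v .
\end{equation}

For $\g\ne e$ choose a point $m_\g$ on a geodesic from $e$ to $\g$ with $|m_\g|=\lfloor|\g|/2\rfloor$. Put $\chi_\g=\rho_{m_\g}(\cdot,\g)/\rho_{m_\g}(e,\g)$. The denominator is at least $1/4$. Define $\mathcal Q(A,B)(e)=0$ and
\[
\mathcal Q(A,B)(\g)=\sum_{u,v}\big(\chi_\g(u)-\chi_\g(v)\big)A(u)\,T(u^{-1}v)\,B(v^{-1}\g),\qquad\g\ne e .
\]
Since $\chi_\g(e)-\chi_\g(\g)=1$, the $(e,\g)$-entry of \eqref{comm} reads
\begin{equation}\label{quad}
R(\g)=\mathcal Q(U,U)(\g),\qquad\g\ne e .
\end{equation}

\begin{lemma}\label{lmQQ}
If $\alpha,\beta\ge0$ and $\alpha+\beta\le a/2$, then $\|\mathcal Q(A,B)\|_{(\alpha+\beta)/2}\le C[A]_\alpha[B]_\beta$.
\end{lemma}

\begin{proof}
Write $m=m_\g$ and $u=mh$. We have $|\chi_\g(u)-\chi_\g(v)|\le4e^{-a|h|}e^{ad(u,v)}$. Both $|u|$ and $|u^{-1}\g|$ are at most $|\g|/2+|h|+1$. Absorb the sum over $v$ into $B$ by means of \eqref{heat}, and distribute the weights. It remains to prove $\|q\|_{\ell_2}\le C\|f\|_{\ell_2}\|g\|_{\ell_2}$ for non-negative $f,g$, where
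\[
q(\g)=\sum_he^{-a|h|/2}f(m_\g h)\,g(h^{-1}m_\g^{-1}\g).
\]

Consider the terms with $|h|=k$. Since $(e|\g)_m=0$, either $(e|u)_m\le\delta_0$ or $(u|\g)_m\le\delta_0$. The two cases are exchanged by inversion in $\Gamma$, so we treat the first one. Let $f_m(h)=f(mh)$ if $|h|=k$ and $(e|mh)_m\le\delta_0$, and let $f_m(h)=0$ otherwise.

Suppose that the same $u=mh$ arises from two points $m,m'$. Then $(m|e)_u$ and $(m'|e)_u$ are at least $k-\delta_0$. Hence $(m|m')_u\ge k-2\delta_0$, that is, $d(m,m')\le4\delta_0$. It follows that $\sum_m\|f_m\|^2\le C\|f\|^2$.

The terms in question add up to $e^{-ak/2}(f_{m_\g}*g)(m_\g^{-1}\g)$. By \eqref{RD}, the squared $\ell_2$-norm of this function of $\g$ is at most
\[
e^{-ak}\sum_m\|f_m*g\|^2\le Ce^{-ak}(1+k)^{2\sigma}\|f\|^2\|g\|^2 .
\]
Take square roots and sum over $k$.
\end{proof}

\subsection{Finiteness at the bottom of the spectrum}

The following is a version of a theorem of Y.~Guivarc'h (compare \cite[Lemma 2.1]{LL}).

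\begin{lemma}\label{lmG}
As $w\uparrow w_0$, the trace $\tau(R(w))$ stays bounded, and $R(w)$ converges to a kernel $R_*$ in every $\B_\alpha$, $\alpha>0$. Moreover $\|R_*(\g)\|_{HS}\to0$ as $|\g|\to\infty$.
\end{lemma}

\begin{proof}
Let $A$ be a positive semidefinite invariant operator, and put $y(\g)=\|A^{1/2}(\g)\|_{HS}$. Then $\|y\|^2_{\ell_2}=\tau(A)$ and $\|A(\g)\|_{HS}\le(y*y)(\g)$. By \eqref{RD} and duality, the $\ell_2$-norm of $y*y$ on the ball of radius $r$ is at most $C(1+r)^\sigma\tau(A)$. Hence
\begin{equation}\label{tr}
\sup_\g\|A(\g)\|_{HS}\le\tau(A),\qquad\|A\|_\alpha\le C_\alpha\tau(A)\quad(\alpha>0).
\end{equation}

Suppose that $\tau(R(w))\to\infty$. Along a subsequence, $R(w)/\tau(R(w))$ converges weakly in every $\B_\alpha$, $\alpha>0$, to a non-negative symmetric invariant kernel $k$. By \eqref{alg}, $k=w_0Tk=w_0^2TkT$. Taking traces in \eqref{alg} gives $w_0^2\sum_\g(k(\g),T^2(\g))_{HS}=1$, so $k\ne0$. Hence $k>0$ almost everywhere. It follows that
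\[
\sum_nw_0^n(T^nf,f')=\infty\quad\text{for all non-zero }f,f'\ge0 .
\]

Let $h\ge0$ be locally integrable with $w_0Th\le h$. Then $\sum_nw_0^nT^n(h-w_0Th)\le h$, so in fact $w_0Th=h$. Apply this to $\min(h_1,ch_2)$, where $c>0$ and $h_1,h_2$ are positive solutions of $w_0Th=h$. We see that $(h_1-ch_2)^+$ is a solution too, so it is either zero or positive almost everywhere. As $c$ is arbitrary, $h_1$ and $h_2$ are proportional.

Therefore $k(\xi,\xi')=h(\xi)h(\xi')$ for some $h>0$, and $h$ is periodic because $k$ is invariant. Then $\|k(\g)\|_{HS}$ is a positive constant. Since $\Gamma$ grows exponentially, this contradicts $k\in\B_\alpha$ for small $\alpha$.

Thus the increasing function $\tau(R(w))$ is bounded. The remaining claims follow from \eqref{tr} applied to $R(w')-R(w)$ with $w<w'<w_0$, and from $R(w)\in\B_0$.
\end{proof}

\subsection{Analytic continuation}

Put $\beta=a/100$.

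\begin{lemma}\label{lmC}
There are $k\in\mathbb N$ and a $\B_\beta$-valued function $\Phi$, holomorphic near $0$, such that $\Phi(0)=R_*$ and
\[
R(w)=\Phi\big((w_0-w)^{1/k}\big)
\]
for all $w\notin[w_0,\infty)$ close to $w_0$.
\end{lemma}

\begin{proof}
Consider the continuous polynomial maps from $\C\times\B_\beta$ to $\B_\beta$ given by
\begin{align*}
F_1(w,A)&=A-T-wT^2-w^2T\big(A(e)\delta_e+\mathcal Q(1+wA,1+wA)\big)T,\\
F_2(w,A)&=A-T-wTA .
\end{align*}
By \eqref{alg} and \eqref{quad}, their common zero set $\mathcal Z$ contains the graph of $R$. Hence it contains $(w_0,R_*)$. At these points, with $U=1+wA$,
\[
\partial_AF_1\,Y=Y-w^2T\big(Y(e)\delta_e+w\mathcal Q(Y,U)+w\mathcal Q(U,Y)\big)T .
\]
Since $[U]_{\beta/2}<\infty$, Lemma \ref{lmQQ} shows that the expression in brackets is a bounded map of $Y\in\B_\beta$ into $\B_{3\beta/4}$. Thus $\partial_AF_1$ is the identity minus a compact operator.

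Let $P$ be the orthogonal projection onto the range of $\partial_AF_1(w_0,R_*)$. By the implicit function theorem, $\{PF_1=0\}$ is a finite-dimensional complex manifold near $(w_0,R_*)$. In this manifold $\mathcal Z$ is the common zero set of a family of holomorphic functions. Hence it is an analytic set \cite{Chi}.

We claim that for $0<w<w_0$ the set $\mathcal Z$ coincides with the graph of $R$ near $(w,R(w))$. Suppose that both $\partial_AF_1$ and $\partial_AF_2$ annihilate $Y$ at this point. Here $[U]_0<\infty$. So the first equation and Lemma \ref{lmQQ} show that $Y\in\B_\alpha$, $\alpha\le\beta$, implies $Y\in\B_{\alpha/2}$. Thus $Y\in\B_\alpha$ for all $\alpha>0$.

The second equation is $Y=wTY$. Left multiplication by $T$ has norm at most $\|T\|$ in $\B_0$. By \eqref{heat}, its norm in $\B_\alpha$ is at most $\|T\|+C\alpha$ for small $\alpha$. Since $w\|T\|<1$, we get $Y=0$. So $\partial_A(F_1,F_2)$ is injective. It is bounded below because its first component is Fredholm. This gives local uniqueness of solutions and proves the claim.

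Consequently, for $w<w_0$ close to $w_0$, the points $(w,R(w))$ lie on one-dimensional components of the germ of $\mathcal Z$ at $(w_0,R_*)$. There are finitely many such components, so one of them contains a sequence of these points with $w\uparrow w_0$. By Puiseux's theorem \cite{Chi}, it has a parametrization $\zeta\mapsto(w_0-\zeta^k,\Phi(\zeta))$. After multiplying $\zeta$ by a root of unity, one point of the sequence corresponds to some $\zeta>0$. By the claim, $\Phi(\zeta)=R(w_0-\zeta^k)$ near this value. By analyticity, this holds throughout the sector $|\arg\zeta|<\pi/k$ of the parameter disc.
\end{proof}

\subsection{Exponential decay}

\begin{lemma}\label{lmE}
There are $c,C>0$ such that $\|U(w)(\g)\|\le Ce^{-c|\g|}$ for all $w\notin[w_0,\infty)$ close to $w_0$.
\end{lemma}

\begin{proof}
Put $U(w_0)=1+w_0R_*$. For $x\in\Gamma$ let $\vartheta_x$ be multiplication by $e^{-ad(x,\cdot)/2}$, and let
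\[
b_w(n)=\max_{d(x,y)=n}\|\vartheta_xU(w)\vartheta_y\| .
\]
Decompose $\Gamma$ into spheres around $x$ and around $y$, and apply \eqref{RD} to each pair of spheres. This gives, for every invariant kernel $A$,
\begin{equation}\label{wt}
\|\vartheta_x^{1/2}A\vartheta_y^{1/2}\|\le Ce^{2\beta d(x,y)}[A]_\beta .
\end{equation}
By Lemma \ref{lmC}, $[U(w)]_\beta$ is bounded near $w_0$, and $b_w(n)\to b_{w_0}(n)$ as $w\to w_0$ for each $n$.

First we show that $b_{w_0}(n)\to0$ as $n\to\infty$. For $0<w<w_0$ the operator $U(w)$ is positive. So the Cauchy inequality and \eqref{wt} with $x=y$ bound $\|\vartheta_x^{1/2}U(w)\vartheta_y^{1/2}\|$ uniformly in $x,y,w$. The bound persists at $w_0$. Hence cutting $\vartheta_x$ and $\vartheta_y$ off outside balls of radius $r$ changes $\vartheta_xU(w_0)\vartheta_y$ by at most $Ce^{-ar/4}$ in norm. For fixed $r$, the remaining blocks tend to zero by Lemma \ref{lmG}.

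Next let $n=d(x,y)$ be large, and let $m$ lie on a geodesic from $x$ to $y$ with $d(x,m)=\lfloor n/2\rfloor$. Let $O_x,O_y$ be the balls of radius $n/4$ around $x,y$. For $x'\in O_x$ and $y'\in O_y$, both $(x|x')_m$ and $(y|y')_m$ are at least $n/4-1$. Since $(x|y)_m=0$, hyperbolicity gives $(x'|y')_m\le2\delta_0$.

By \eqref{frink}, the function $\chi=\min\{1,16\rho_m(\cdot,O_y)\}$ equals $1$ on $O_x$ and $0$ on $O_y$. By \eqref{frink} and \eqref{heat}, $\|\vartheta_m^{-1}[\chi,T]\vartheta_m^{-1}\|\le C$. By \eqref{comm},
\[
1_{O_x}U1_{O_y}=w\,1_{O_x}U[\chi,T]U1_{O_y}.
\]
The remaining part of $\vartheta_xU\vartheta_y$ has norm at most $Ce^{-an/16+2\beta n}$ by \eqref{wt}. Thus, with $C_1$ independent of $w$ near $w_0$,
\[
b_w(n)\le C_1b_w(\lfloor n/2\rfloor)\,b_w(\lceil n/2\rceil)+C_1e^{-an/25}.
\]

Choose $n_0$ so large that this holds for $n>2n_0$, that $e^{-an_0/25}\le(2C_1)^{-2}$, and that $b_{w_0}(n)\le1/(8C_1)$ for $n\ge n_0$. For $w$ close to $w_0$ we then have $b_w(n)\le1/(4C_1)$ when $n_0\le n\le2n_0$. Let $c=\min\{a/50,(\log2)/(2n_0)\}$. By induction, $b_w(n)\le(2C_1)^{-1}e^{-cn}$ for all $n\ge n_0$. Finally, $\|U(w)(\g)\|\le b_w(|\g|)$.
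\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th3}]
For $z\in\C_+$ close to $\lambda_0$ we have
\[
(H^0-z)^{-1}=U(e^z)\int_0^1e^{rz}e^{-rH^0}dr .
\]
The integral is entire in $z$, and by \eqref{heat} its blocks decay faster than any exponential. The function $(w_0-e^z)^{1/k}$ continues from $\C_+$ across $(\lambda_0,\lambda_0+\delta)$. So for small $\delta$, Lemma \ref{lmC} gives (R1) and Lemma \ref{lmE} gives (R2).

By (R1), $\mu_o^0$ has a real-analytic density on $J$. It remains to show that this density is not identically zero. Every bounded compactly supported $f$ satisfies $|f|\le CT\phi_o$. Hence $(T^nf,f)\le C^2(T^{n+2}\phi_o,\phi_o)$ for all $n$. Such $f$ are dense, so $\lambda_0\in\operatorname{supp}\mu_o^0$. By Lemma \ref{lmG}, $\mu_o^0$ has no atom at $\lambda_0$. Therefore $\mu_o^0(J)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first limit in \eqref{mainlim} follows from Theorems \ref{th2} and \ref{th3}. Since $\|H^\eps-H^0\|\le C\eps$, the measures $\E\mu_x^\eps$ converge weakly to $\mu_x^0$, which has no atoms in $J$. This gives the second limit. For small $\eps$, the event that $H^\eps$ has absolutely continuous spectrum in $I$ therefore has positive probability. It is $\Gamma$-invariant, so by ergodicity of the Bernoulli shift it has probability one.

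Now let $M=\mathbb H^n$, $V=0$ and $z=(n-1)^2/4+\xi^2$. The resolvent continues holomorphically in $\xi$ across the positive half-axis, as an operator from $L_{2,\mathrm{comp}}$ to $L_{2,\mathrm{loc}}$. At distance $r\ge1$ its kernel is $O(e^{-((n-1)/2+\Im\xi)r})$, locally uniformly in $\xi$ (see \cite{GZ}). Thus $J=((n-1)^2/4,\infty)$ is regular. The density of $\mu_x^0$ is analytic on $J$ and has integral $1$, so $\mu_x^0(I)>0$. The rest of the argument is unchanged.
\end{proof}

\begin{remark}
Every gap of $H^0$ shrinks by at most $C\eps$ under the perturbation \eqref{model}. Thus, when the group is non-elementary hyperbolic, the coverings with many gaps constructed in \cite{LP,ST} keep at weak disorder both their gaps and extended states in their lowest band.
\end{remark}

\begin{remark}
We do not claim that the spectrum in $I$ is purely absolutely continuous for fixed $\eps>0$. On manifolds the rank-one form of the impurities is used in \eqref{rank1}, so random multiplicative potentials and random metrics are not covered. On graphs, \eqref{model} includes the ordinary random potential.
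\end{remark}

\end{document}
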